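\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\allowdisplaybreaks

\begin{document}

\title{On the failure of helicity conservation for weak solutions of the 3D Euler equations with more than half a derivative}
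\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The helicity of a velocity field is well defined when the field belongs to $H^{1/2}$. We show that this regularity does not force a weak solution of the three-dimensional Euler equations to conserve it. There is an exponent $\beta>1/2$ such that any smooth helicity profile and any smooth positive energy profile are attained together by a weak solution in $C([0,1];H^\beta(\T^3))$. In particular, the helicity can change while the energy stays constant. Previous constructions were limited to $\beta<1/2$, where only a generalised helicity is available.

The proof rests on a convex integration scheme for the planar Euler equations which passes the exponent $1/2$. Its building blocks are trains of small vortex pairs travelling along closed material curves.
\end{abstract}

\noindent\textbf{Mathematics Subject Classification:} 35Q31 (primary), 35D30, 76B47, 76F02 (secondary)

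\section{Introduction}

Besides the kinetic energy, smooth flows of an ideal incompressible fluid have a second quadratic invariant, the helicity. We ask whether it is conserved by all weak solutions that are regular enough for it to be defined. On the torus $\T^3=(\R/\mathbb{Z})^3$, the velocity $u$ and the pressure $p$ obey the Euler equations
\begin{equation}\label{euler}
\partial_t u+\Div(u\otimes u)+\nabla p=0,\qquad \Div u=0 .
\end{equation}
A weak solution is a square integrable field that satisfies \eqref{euler} in the sense of distributions. If $u(t)\in H^{1/2}(\T^3)$, its helicity is
\begin{equation}\label{hel}
\mathcal H(t)=\langle \curl u(t),u(t)\rangle_{H^{-1/2}\times H^{1/2}} .
\end{equation}
This quantity goes back to Moreau \cite{Moreau} and Moffatt \cite{Moffatt}, and it measures the linking of the vortex lines.

Many sufficient conditions for its conservation are known, see for instance \cite{Chae,CCFS,DeRosa}. The condition in \cite{CCFS} is $u\in L^\infty_tH^{1/2}\cap L^3_tB^{2/3}_{3,c(\mathbb N)}$. Boutros and Titi \cite{BT} studied weak solutions in $L^\infty_tH^{1/2+}$, which they call functional vorticity solutions. Assuming also that $u\in L^3_tW^{1/2+,3}$, they derived a local helicity balance with a defect term, and proved conservation when the defect vanishes. Inversi and Sorella \cite{IS} obtained a local balance for bounded solutions in $L^2_tH^{1/2}$. Each of these criteria asks for more than is needed to define \eqref{hel}. To our knowledge, it was not known whether any extra assumption is necessary.

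In the opposite direction, convex integration \cite{DLS,Isett} yields solutions that do not conserve the energy. The intermittent schemes of \cite{BMNV,NV} reach $C_tH^\beta$ for all $\beta<1/2$. The result closest to ours is due to Giri, Kwon and Novack \cite{GKN}. They defined a generalised helicity for certain fields below $H^{1/2}$, and prescribed it together with the energy for solutions in $C_tH^\beta$, $\beta<1/2$. They leave open the question of Buckmaster and Vicol \cite[Conjecture 2.7]{BV} whether the helicity can vary for a solution in $C_tH^{1/2}$.

We answer this question. Our main result, Theorem \ref{main}, gives an exponent $\beta>1/2$ such that, for all smooth functions $h$ and $e>0$ on $[0,1]$, there is a weak solution with
\[
u\in C([0,1];H^\beta(\T^3)),\qquad \mathcal H(t)=h(t),\qquad \|u(t)\|_{L^2}^2=e(t).
\]
Thus the functional vorticity solutions of \cite{BT} need not conserve helicity. The number $\beta-1/2$ is small, and we do not prove that the Besov exponent $2/3$ is sharp.

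The first idea of the proof is a reduction to the plane. We take $u=(v,\Theta)$ independent of $x_3$. The scalar $\Theta$ is locally constant outside two strips, one of which is pinched to a point. A jump of the pressure at the pinch lets the circulation along that strip change, and with it the helicity. The Reynolds stress needed to sustain the jump can be placed where $\Theta$ is locally constant, so only $v$ has to be corrected.

The second idea concerns this correction. Heuristically, an iteration passes $H^{1/2}$ only if it reduces the $L^1$ norm of the residual force. We use closed strings of uniform tension, because the curl of the force of such a string is a measure, rather than the derivative of a measure. Each string is realised by a train of vortex pairs, which are steered by giving them a small net circulation. Moving dipoles of variable size, with correctors in time, were introduced into convex integration by Bru\`e, Colombo and Kumar \cite{BCK}. Their dipoles move along straight lines and give vorticity in $L^p$ for some $p>1$. Our use of pointwise amplitudes and local time scales is in the spirit of \cite{BMNV,NV}.

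The paper is organised as follows. In Section \ref{sec2} we state the planar result and deduce the main theorem from it. Strings are constructed in Section \ref{sec3} and replaced by vortex pairs in Section \ref{sec4}. The iteration is carried out in Section \ref{sec5}, and Section \ref{sec6} describes what remains open. Appendix \ref{app} contains three auxiliary lemmas.

In the plane we write $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\curl v=\nabla^\perp\cdot v$. The Newtonian potential is denoted by $\Delta^{-1}$. A \emph{stress} is a symmetric $2\times2$ matrix field $R$, and $R^\circ$ is its trace-free part. We put
\[
\cD R=\curl\Div R,\qquad D_t=\partial_t+v\cdot\nabla,\qquad
\cN_v(w)=\partial_tw+\Div(v\otimes w+w\otimes v+w\otimes w).
\]
The operator $\cD$ annihilates Hessians and scalar multiples of the identity. All $C^n$ norms are taken in space and time jointly.

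\section{Weak solutions with prescribed helicity and energy}\label{sec2}

We measure the error of an approximate solution by a local length $\ell$ and a local velocity $A$. Let $k=200$. The integer $m>k$ and the numbers $\epsilon\in(0,1)$ and $\beta_0\in(\frac12,\frac23)$ are absolute constants, which are fixed in Sections \ref{sec3} and \ref{sec5}.

\begin{definition}
Let $\cU\subsetneq\T^2$ be open. Let $v$ be a smooth divergence-free field and $R$ a smooth stress on $\cU\times\R$. For positive functions $\ell,A$ we put $\tau=\ell/A$ and define, pointwise,
\[
|f|_n=\max \ell^a\tau^b|\partial f| .
\]
Here $\partial$ runs over the compositions, in any order, of $a$ spatial derivatives and $b$ copies of $D_t$, with $a+b\le n$. We call $(\ell,A)$ a \emph{gauge} for $(v,R)$ if both functions are locally Lipschitz, $\ell\le\dist(x,\partial\cU)$, and
\begin{gather}
\ell|\nabla\log f|+\tau|D_t\log f|\le1\quad\text{a.e., for } f\in\{\ell,A\},\label{G1}\\
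|\nabla v|_m\le\tau^{-1},\qquad |R|_k\le\epsilon A^2.\label{G2}
\end{gather}
The \emph{cost} of the gauge is $\sup_t\int_{\cU}A^2\ell^{-2\beta_0}\,dx$.
\end{definition}

\begin{remark}\label{rem}
(a) The quantity $|f|_n$ does not increase when $\ell$ decreases or $A$ increases.
(b) If \eqref{G1} and \eqref{G2} hold with a factor $C\geq1$ on the right, then $(\ell/C,CA)$ is a gauge, and the cost grows by at most $C^4$.
(c) If $|w|_n\le CA$, then by the product rule, replacing $D_t$ by $D_t+w\cdot\nabla$ increases $|f|_n$ by at most a constant factor.
\end{remark}

Let $\mathcal X$ be the class of fields that are bounded in time with values in $H^{\beta_0}$, and continuous in time with values in $H^\beta$ for every $\beta<\beta_0$. The next theorem is proved in Sections \ref{sec3}--\ref{sec5}.

\begin{theorem}\label{planar}
Suppose that $v_0\in L^\infty(\R;L^2(\cU))$ and that $(v_0,R_0)$ has a gauge of finite cost $\mathcal C$. Then there is a divergence-free field $W\in\mathcal X$ on $\T^2\times\R$, vanishing outside $\cU$, such that $\cN_{v_0}(W)+\Div R_0$ is a gradient on $\T^2$ and $\sup_t\|W(t)\|_{H^{\beta_0}}^2\le C\mathcal C$. Here $R_0$ is extended by zero.
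\end{theorem}

\begin{corollary}\label{compact}
The planar Euler equations have a nonzero weak solution in $\mathcal X$ with compact support in $\R^2\times\R$.
\end{corollary}

\begin{proof}
Let $\cU=B_{1/4}$. Take nonzero $\chi\in C_c^\infty(\R)$ and nonzero radial $\Phi\in C_c^\infty(\cU)$, and for small $s>0$ set
\[
v_0=\chi(s^2t)\nabla^\perp\Delta\Phi,\qquad
R_0=s^2\chi'(s^2t)\big(\nabla\nabla^\perp\Phi+(\nabla\nabla^\perp\Phi)^{\top}\big).
\]
Then $\partial_tv_0=\Div R_0$, and $v_0\cdot\nabla v_0$ is a gradient. The radial functions $\ell=A=\min\{s,\dist(x,\partial\cU)\}$ satisfy \eqref{G1} and \eqref{G2} up to a constant independent of $s$. Theorem \ref{planar} gives a solution $v_0+W$ with $\|W(t)\|_{L^2}\le Cs^{1-\beta_0}$. It is nonzero for small $s$.
\end{proof}

\begin{proposition}\label{pinch}
Let $h\in C^\infty(\R)$ with $\|h\|_{C^m}\le1$. There is a weak solution $u\in\mathcal X$ of \eqref{euler}, independent of $x_3$, with helicity $h$ and with energy at most an absolute constant $C_0$.
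\end{proposition}

\begin{proof}
We identify $\T^2$ with $[-\frac12,\frac12]^2$ and put $g=-h/2$. Let $\cU$ be the complement of
\[
\Sigma=\{|x_2|\le|x_1|/10\}\cup\{|x_2|\ge9/20\}.
\]
Choose $\Theta$ equal to $1$ on $\cU\cap\{x_2>0\}$ and to $0$ on $\cU\cap\{x_2<0\}$, as follows. For $|x_2|\geq1/10$ it is a smooth function of $x_2\in\T$. For $|x_2|\le1/10$ it is a smooth function of $x_2/|\sin\pi x_1|$, which varies only where this ratio lies in $[-\frac1{100},\frac1{100}]$. Then $|\nabla\Theta|\le C/|x|$. Hence $\Theta\in W^{1,q}$ for all $q<2$, and $\Theta\in H^{\beta_0}$.

Let $\Psi\in C^\infty(\T)$ equal $-x_2$ for $|x_2|\le1/5$ and vanish for $|x_2|\geq2/5$. We set
\[
v_0=g(t)(1+\Psi'(x_2))e_1,\qquad S=e_1\otimes e_2+e_2\otimes e_1 .
\]
Then $v_0\cdot\nabla\Theta=0$, $v_0\cdot\nabla v_0=0$ and $\partial_tv_0-g'e_1=g'\Div(\Psi S)$. We move this stress off $\Sigma$ by adding a Hessian. The polynomial $P(s,x_2)=\frac12sx_2^2+\frac16s^3-\frac1{24}s$ satisfies
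\[
\nabla^2P=sI+x_2S,\qquad P(x_1+\tfrac12,x_2)-P(x_1-\tfrac12,x_2)=\tfrac12|x|^2 .
\]
Let $\chi_1\in C_c^\infty(-\frac15,\frac15)$ equal $1$ on $[-\frac1{10},\frac1{10}]$. Let $\chi_2$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Define
\[
\Phi=\chi_1(x_2)\Big(P(x_1-\tfrac12,x_2)+\tfrac12|x|^2\chi_2\big(x_1/|x_2|\big)\Big),\qquad R_0=g'(t)\,(\Psi S+\nabla^2\Phi)^\circ .
\]
The function $\Phi$ belongs to $W^{2,\infty}(\T^2)$ and is smooth away from the origin. Therefore $\partial_tv_0-g'e_1-\Div R_0$ is a gradient, and $|\nabla^aR_0|\le C|x|^{-a}$. The stress $R_0$ vanishes where $|x_2|\le\min\{|x_1|,\frac1{10}\}$ and where $|x_2|\geq\frac25$. So $\dist(x,\Sigma)\geq|x|/C$ on its support.

Take $\ell=\dist(x,\Sigma)$ and $A=(\ell/|x|)^{1/2}$, so that $\tau\le1$. Near the pinched strip $v_0=0$, and near the other strip $D_t\ell=0$. It follows that \eqref{G1} and \eqref{G2} hold up to a constant. The cost is at most $C\int_{\cU}\ell^{1-2\beta_0}|x|^{-1}dx<\infty$.

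Let $W$ be given by Theorem \ref{planar} and put $v=v_0+W$. Then $\partial_tv+\Div(v\otimes v)-g'e_1$ is a gradient. We have $v(t)\in L^4$ and $\nabla\Theta\in L^{4/3}$, while $W=0$ outside $\cU$ and $\nabla\Theta=0$ in $\cU$. Hence $\Div(\Theta v)=v\cdot\nabla\Theta=0$. A change of frame removes the uniform force, so that
\begin{equation}\label{frame}
u(x,t)=(v-ge_1,\Theta)\Big(x_1+\int_0^tg,\;x_2,\;t\Big)
\end{equation}
is a weak solution of \eqref{euler}. Translations and additive constants do not affect the helicity, and $\curl(v,\Theta)=(\partial_2\Theta,-\partial_1\Theta,\curl v)$. Mollifying $v$ and integrating by parts, we find
\begin{equation}\label{helformula}
\mathcal H(t)=2\int_{\T^2}(v_1\partial_2\Theta-v_2\partial_1\Theta)\,dx=2g(t)\int_{|x_2|\geq9/20}\partial_2\Theta\,dx=-2g(t)=h(t).
\end{equation}
The energy bound follows from the estimate in Theorem \ref{planar}.
\end{proof}

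We now come to the main result.

\begin{theorem}\label{main}
Let $\frac12<\beta<\beta_0$. For all smooth $h:[0,1]\to\R$ and $e:[0,1]\to(0,\infty)$, there is a weak solution $u\in C([0,1];H^\beta(\T^3))$ of \eqref{euler} such that
\[
\mathcal H(t)=h(t),\qquad\|u(t)\|_{L^2}^2=e(t)\qquad\text{for all }t\in[0,1].
\]
\end{theorem}

\begin{proof}
Extend $h$ and $e>0$ smoothly to $\R$, constant for large $|t|$. The scaling $u\mapsto\mu u(nx,\mu nt)$, $n\in\mathbb N$, multiplies the energy by $\mu^2$ and the helicity by $\mu^2n$. Taking $\mu$ small and then $n$ large, we reduce to the case $\|h\|_{C^m}\le1$ and $e\geq C_0+1$ on $\R$. Let $u$ be the solution from Proposition \ref{pinch}. It remains to supply the energy $f_0=e-\|u\|^2_{L^2}\geq1$.

The energy of a planar solution in $\mathcal X$ is H\"older continuous with exponent $\alpha_0=2\beta_0/(2-\beta_0)$, by an argument from \cite{IsettTime}. Indeed, mollification at scale $s$ changes the energy by $O(s^{2\beta_0})$. Since $H^{\beta_0}(\T^2)\subset B^{\beta_0-1/3}_{3,\infty}$, the commutator estimate of \cite{CET} bounds the derivative of the mollified energy by $Cs^{3\beta_0-2}$. One then takes $s^{2-\beta_0}=|t-t'|$.

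This applies to $f_0$. It also applies to the energy $e_0$ of the solution $\bar v$ of Corollary \ref{compact}, which we rescale so that $\operatorname{supp}e_0\subset[-1,1]$ and $\int e_0=1$. Fix $\alpha$ with $2\beta/(2-\beta)<\alpha<\alpha_0$. For large numbers $M$, $N\in\mathbb N$ and $K$, chosen in this order, put
\[
\delta_n=M^{-n}\sup f_0,\qquad t_n^\alpha=\frac{\delta_{n+1}}{4\cdot3^nK}.
\]
Suppose that $\delta_{n+1}\le f_n\le2\delta_n$ and $[f_n]_{C^\alpha}\le3^nK$, as is the case for $n=0$. Define
\[
c_{n,i}=\frac1{t_n}\int_{it_n/N}^{(i+1)t_n/N}(f_n-\delta_{n+1})\,dt\geq0,\qquad
f_{n+1}(t)=f_n(t)-\sum_{i\in\mathbb Z}c_{n,i}\,e_0\Big(\frac t{t_n}-\frac iN\Big).
\]
The sum differs from the convolution of $f_n-\delta_{n+1}$ with $t_n^{-1}e_0(\cdot/t_n)$ by at most $C\delta_nN^{-\alpha_0}$ uniformly. By interpolation, the difference has $C^\alpha$ seminorm at most $C\delta_nN^{\alpha-\alpha_0}t_n^{-\alpha}$. The convolution is within $\delta_{n+1}/4$ of $f_n-\delta_{n+1}$. For $N$ large in terms of $M$, we obtain $|f_{n+1}-\delta_{n+1}|\le\delta_{n+1}/2$ and $[f_{n+1}]_{C^\alpha}\le3^{n+1}K$. By induction,
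\[
f_0(t)=\sum_{n,i}c_{n,i}\,e_0(t/t_n-i/N).
\]

The term $(n,i)$ is the energy of the solution $Lt_n^{-1}\bar v(x/L,t/t_n-i/N)$, where $L^4=c_{n,i}t_n^2$. The square of its $H^\beta$ norm is at most $C\delta_n^{1-\beta/2}t_n^{-\beta}$. This decays geometrically if $M$ is large, by the choice of $\alpha$. For each $n$, at most $2N+1$ terms are active at a time. The radii $L$ are bounded by a geometric sequence, which is small if $K$ is large.

In the proof of Proposition \ref{pinch}, the pinched strip contains a disc on which $v=0$ and $\Theta$ is constant. We place the rescaled solutions in this disc, with disjoint supports at each time, and add them to $v$. Then \eqref{frame} is still a solution and \eqref{helformula} is unchanged. The added fields have mean zero, so the energy increases by exactly $f_0$.
\end{proof}

\section{On the approximation of a stress by closed strings}\label{sec3}

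This section and the next treat a local problem. Let $Q(s)=B_s\times(-s,s)$, and let $c>0$ be a small absolute constant. We are given a smooth divergence-free field $v$ and a smooth stress $R$ on $Q(30)$ with
\begin{equation}\label{local}
v(0,t)=0,\quad|\nabla v|\le4c,\quad\|v\|_{C^m}\le C,\quad\operatorname{supp}R\subset Q(2),\quad\|R\|_{C^k}\le C\epsilon .
\end{equation}
We work on $Q(20)$. The parameters are powers of one large integer $\lambda$, which we take to be a tenth power:
\[
\sigma=\lambda^{-1/100},\quad\nu=\lambda^{n_1},\quad J=\nu^{n_2},\quad\eta=J^{-n_3},\quad\epsilon=\eta^{n_4},\quad\theta=\lambda^{-3}J^{-1}.
\]
We choose $c$, $m$, the integers $n_1,\dots,n_4$ and $\lambda$ in this order, with $\log(1/\epsilon)\le\lambda^{1/100}$. In Sections \ref{sec3}--\ref{sec5}, constants $C$, including those in exponents, depend only on $c$ and $m$. We write $\Lambda$ for any quantity $\lambda^C$. Thus
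\[
\Lambda\ll\nu,\qquad\nu^C\ll J,\qquad J^C\ll\eta^{-1},\qquad\eta^{-C}\ll\epsilon^{-1}.
\]

When the order of a derivative bound is not displayed, the bound is needed only up to an order depending on $k$. The arguments lose a number of derivatives that depends only on $k$, and $m\geq3k$ is fixed large enough to cover this loss. A function is called \emph{slow} if it and its derivatives are bounded by $\Lambda$. By \eqref{local}, for $n\le m+1$ and $\ell\le1\le\mu$,
\begin{equation}\label{convert}
|\nabla^a\partial_t^bf|\le M\mu^b\ell^{-a-b}\ \text{ for } a+b\le n\quad\Longrightarrow\quad|f|_n\le CM(1+\mu/A)^n .
\end{equation}

Let $\tilde v$ be a mollification of $v$ in space and time at scale $\eta^m$. Then $\|\tilde v\|_{C^m}\le C$ and $\|v-\tilde v\|_{C^{m-1}}\le C\eta^m$, and higher derivatives of $\tilde v$ cost powers of $\eta^{-m}$. Let $\tilde D_t$ be its material derivative, $X(y,t)$ its flow from time $0$, and $Y$ the inverse of $X$. As $c$ is small, $\nabla X$ is close to the identity.

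Let $\varphi_\eta=\eta^{-2}\varphi(\cdot/\eta)$ be a standard spatial mollifier. For a closed curve $\Gamma$, we denote by $T$ the unit tangent, by $ds_\Gamma$ the arclength measure, by $\kappa$ the curvature, and by $\kappa'$ its arclength derivative. Two integrations by parts give
\begin{equation}\label{string}
\cD(T\otimes T\,ds_\Gamma)=\curl(\kappa T^\perp ds_\Gamma)=\kappa'\,ds_\Gamma .
\end{equation}

\begin{proposition}\label{strings}
There are at most $\lambda$ closed curves $\Gamma(t)$, called strings, slow tensions $\cT_\Gamma(t)\in[0,1]$, and a smooth stress $R_1$ supported in $B_7$, such that
\begin{equation}\label{stringid}
\cD R+\epsilon\sum_\Gamma\cT_\Gamma\,(\kappa'ds_\Gamma)*\varphi_\eta=\cD R_1 .
\end{equation}
Each string is the image under $X(\cdot,t)$ of a fixed ellipse in $B_5$ with axes comparable to $\sigma^2$. Moreover, with $d_\Gamma=\eta+\dist(x,\Gamma(t))$,
\[
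|R_1|_k\le C\epsilon\lambda^{-3/2}\qquad\text{for }\ \ell=\min\{\lambda^{-1},\min_\Gamma d_\Gamma\},\quad A=\lambda^{-3/4}.
\]
\end{proposition}

\begin{proof}
We estimate derivatives in the coordinates $(y,t)$, where $x=X(y,t)$. In these coordinates $\tilde D_t$ becomes $\partial_t$. The symbol $\nabla$ still refers to $x$.

\emph{Step 1: families of ellipses.} Let $E$ range over the three products of $\operatorname{diag}(1,2)$ with the rotations by $0,\pm2\pi/3$, the rotation acting first. Let $\chi$ be smooth, positive on $(1,2)$ and zero elsewhere. For a centre $y_0$, put $\phi=\sigma^{-2}|E(Y-y_0)|$, and let $T$ be the tangent to the level curves of $\phi$. We can write
\[
\sigma^2\chi(\phi)|\nabla\phi|\,T\otimes T=M_E\big(y,t,\sigma^{-2}(y-y_0)\big),
\]
where $M_E(y,t,\xi)$ is a smooth function of $\nabla Y$ and $\xi$, compactly supported in $\xi$. Put $\bar M_E=\int M_E^\circ\,d\xi$.

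When $\nabla Y=I$, the three matrices $\bar M_E$ are nonzero and form angles of $2\pi/3$ in the plane of trace-free stresses. For $\nabla Y$ near $I$, the map $(a_E)\mapsto\sum a_E\bar M_E$ therefore has a smooth linear right inverse, and a smooth null vector with entries at least $1$.

Mollify $R^\circ/\epsilon$ in $(y,t)$ at scale $\sigma$, using a compactly supported kernel whose moments of orders $1,\dots,k-1$ vanish. Call the result $R^{(0)}$. Suppose that the derivatives of order $j$ of $R^{(i)}$ are $O(\sigma^{i-j})$. We solve $\sum a^{(i)}_E\bar M_E=-R^{(i)}$ with the right inverse. We then add $C\sigma^i$ times the null vector, cut off outside the support of $R^{(i)}$, so that $a_E^{(i)}\geq0$. The stress
\begin{align*}
R^{(i+1)}&=R^{(i)}+\sum_E\int a^{(i)}_E(y-\sigma^2\xi,t)M_E^\circ(y,t,\xi)\,d\xi\\
&=\sum_E\int\big(a^{(i)}_E(y-\sigma^2\xi,t)-a^{(i)}_E(y,t)\big)M_E^\circ(y,t,\xi)\,d\xi
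\end{align*}
has derivatives $O(\sigma^{i+1-j})$. Put $a_E=\sum_{i<k}a^{(i)}_E$. The cutoffs can be chosen so that $a_E$ is supported in $B_4$.

We now replace the integrals by Riemann sums over $y_0=y-\sigma^2\xi\in\sigma^3\mathbb Z^2$. The mesh in $\xi$ is $\sigma$, so by Poisson summation the error is $O(\sigma^k)$. Each derivative at fixed $y_0$ costs $\sigma^{-2}$. Hence the trace-free part of
\begin{equation}\label{families}
\epsilon^{-1}R+\sum_{E,y_0}\sigma^4a_E(y_0,t)\,\chi(\phi)|\nabla\phi|\,T\otimes T
\end{equation}
has derivatives of order $j\le k$ bounded by $C\sigma^{k-2j}=C\lambda^{-2}\sigma^{-2j}$. The sum has $O(\sigma^{-6})$ terms, of which $O(\sigma^{-2})$ are nonzero at any point.

\emph{Step 2: finitely many curves.} Divide $[1,2]$ into $n=\lambda^{9/10}$ equal intervals. On each, take the two-point Gauss rule for the weight $\chi$. This gives nodes $s_i$ and positive weights $\varpi_i$. The rule is exact on quadratic polynomials, so
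\[
\sum_i\varpi_i\delta_{s_i}-\chi=F''',
\]
where $F$ is supported in $[1,2]$ and $|F^{(j)}|\le Cn^{j-3}$ away from the nodes. The strings are the curves $\{\phi=s_i\}$, with tensions $\sigma^4a_E(y_0,t)\varpi_i$. Their number is at most $C\sigma^{-6}n\le\lambda$.

Passing from a term of \eqref{families} to its strings adds $\sigma^4a_EF'''(\phi)|\nabla\phi|T\otimes T$. With $g=|\nabla\phi|^{-1}$ and $N=g\nabla\phi$, we have
\begin{gather*}
\nabla^2\big(gF'(\phi)\big)=F'''(\phi)|\nabla\phi|(I-T\otimes T)+F''(\phi)H+F'(\phi)\nabla^2g,\\
H=\nabla\phi\otimes\nabla g+\nabla g\otimes\nabla\phi+g\nabla^2\phi .
\end{gather*}
Since $T\cdot\nabla g=-g^2\nabla^2\phi(T,N)$, we have the cancellation $H(T,N)=0$. Thus $H=H(T,T)I+\tilde g\,\nabla\phi\otimes\nabla\phi$ for a scalar $\tilde g$. Subtracting $\nabla^2(\tilde gF(\phi))$ removes $F''$, and we obtain
\[
\cD\big(F'''(\phi)|\nabla\phi|T\otimes T\big)=\cD\big(F'(\phi)H_1+F(\phi)H_0\big),
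\]
where the stresses $H_0,H_1$ have derivatives $O(\sigma^{-2-2j})$.

By \eqref{string}, it follows that $\cD R+\epsilon\sum\cT_\Gamma\kappa'ds_\Gamma=\cD\tilde R$ with $|\tilde R|\le C\epsilon n^{-2}\le C\epsilon\lambda^{-3/2}$. As $\tilde D_t\phi=0$, each time derivative of $\tilde R$ costs at most $\sigma^{-2}\le\lambda^{1/4}$. Off the strings, each spatial derivative costs at most $n\sigma^{-2}\le\lambda$.

\emph{Step 3: smoothing.} Put $R_1=R-R*\varphi_\eta+\tilde R*\varphi_\eta$, so that \eqref{stringid} holds. The difference $R-R*\varphi_\eta$ is $O(\epsilon\eta)$ in $C^{k-1}$ and $O(\epsilon)$ in $C^k$. This suffices, because $\ell,\tau\le\lambda^{-1/4}$. For the last term we write
\[
(\tilde R*\varphi_\eta)(X(y,t),t)=\int\tilde R(X(y+\eta\xi,t),t)\,\varphi\Big(\frac{X(y,t)-X(y+\eta\xi,t)}\eta\Big)d\xi .
\]
The second factor has bounded derivatives in $(y,t)$. So the bounds of Step 2 persist at distance greater than $2\eta$ from the strings. Closer to them, we first place the spatial derivatives on $\varphi_\eta$, at a cost of $\eta^{-1}$ each. Finally, Remark \ref{rem}(c) allows us to replace $\tilde D_t$ by $D_t$.
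\end{proof}

\section{On the replacement of strings by vortex pairs}\label{sec4}

We use the vortex pairs $\Omega(\kappa,x)$ of Lemma \ref{pairs}. They are exact solutions that move with unit speed along circles of curvature $\kappa$. Their total circulation is $\gamma\kappa+O(\kappa^2)$, with $\gamma>0$.

Fix a string $\Gamma$, with tension $\cT$ and length $L(t)$. Parametrise it at constant speed by $Z(t,\xi)$, $\xi\in\R/\mathbb Z$, in such a way that $Z(t,0)$ moves with $\tilde v$. Since the string is material, we may define $V$ and $\hat\kappa$ by
\[
(\partial_t+\nu\partial_\xi)Z=\tilde v(Z,t)+VT,\qquad(\partial_t+\nu\partial_\xi)T=V\hat\kappa\,T^\perp .
\]
The functions $Z$, $L^{-1}$, $V-\nu L$ and $\nu(\hat\kappa-\kappa)$ are slow.

Let $\zeta\in C_c^\infty(-5,5)$ equal $1$ on $[-4,4]$, and let $\zeta_0\in C_c^\infty(-3,3)$ equal $1$ on $[-2,2]$. Both take values in $[0,1]$. We define the radius $r(t)$ by
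\[
\vartheta=\epsilon^{3(1-\zeta_0(t))},\qquad r^2=\frac{\epsilon\,\vartheta\,(\cT+\nu^{-1})}{\gamma J\nu^2L}.
\]
Then $\epsilon^3\le r\le\epsilon^{1/2}$, and $r\le\epsilon^2$ where $\zeta\ne1$. The function $J\nu^2r^2/\epsilon$ is slow, and $|\partial_t^b\log r|\le\nu^{2b}$ for $b\geq1$.

For $j=1,\dots,J$, put $\xi_j=\nu t+j/J$ and $\tilde z_j=Z(t,\xi_j)$. The centre $z_j$ of the $j$th pair solves
\begin{equation}\label{ode}
\dot z_j=v(z_j,t)+(VT)(t,\xi_j),\qquad|z_j(0)-\tilde z_j(0)|\le\eta/10 .
\end{equation}
The freedom in $z_j(0)$ will be used to prevent collisions. We have $|\dot z_j|\le\nu$. By Gr\"onwall's inequality $|z_j-\tilde z_j|\le\eta$, and the time derivatives of $z_j-\tilde z_j$ are bounded by $\eta\nu^C$.

Let $O$ be the rotation with $Oe_1=T$. Evaluating $V,\hat\kappa,O$ at $(t,\xi_j)$, we set
\[
[\Phi]=r^{-2}\Phi\big(r\hat\kappa,\,O^{-1}(x-z_j)/r\big),\qquad q_j=\zeta Vr[\Omega].
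\]
We do this for every string. We write $r_j$ for the radius of the pair $j$, and $\rho_j=r_j+|x-z_j|$. Centres on one string are at least $(\Lambda J)^{-1}$ apart. Therefore
\begin{equation}\label{one}
\text{at any point, at most one pair on each string has }\rho_j\le J^{-2}.
\end{equation}

\begin{proposition}\label{trains}
For every choice of the initial values in \eqref{ode}, there are smooth divergence-free fields $w_j,w_c$ and a smooth stress $R_2$, supported in $B_{15}\times(-5,5)$, with the following properties. The sum $w=w_c+\sum_jw_j$ satisfies
\begin{equation}\label{localid}
\curl\cN_v(w)+\cD R=\cD\Big(R_2+w\otimes w-\sum_jw_j\otimes w_j\Big).
\end{equation}
For $a+b\le m+1$,
\begin{equation}\label{wbound}
|\nabla^a\partial_t^bw_j|\le\eta^{-C}r_j^2\rho_j^{-2-a-b},\qquad|\nabla^a\partial_t^bw_c|\le\eta^{-C}\epsilon .
\end{equation}
Finally, $|R_2|_k\le C\epsilon A_*^2$ with respect to
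\[
\ell_*=\min\{\lambda^{-1},\min_\Gamma d_\Gamma,\min_j\rho_j\},\qquad
A_*^2=\max\Big\{\lambda^{-3/2},\max_{j:\,\rho_j\le J^{-2}}\theta/\rho_j\Big\}.
\]
\end{proposition}

The errors in the proof are built from the following objects.

\begin{definition}\label{packet}
A \emph{packet} with centre $z(t)$, radius $\varrho(t)\le1$, size $M$ and speed $\mu\geq1$ is a function $\varrho^{-2}\Phi((x-z)/\varrho,t)$, where $\Phi(\cdot,t)$ is supported in $\bar B_1$ and
\[
|\nabla^a\partial_t^b\Phi|\le M\mu^b\quad(a,b\geq0),\qquad|\partial_t^bz|,\ |\partial_t^b\log\varrho|\le\mu^b\quad(b\geq1).
\]
A \emph{layer} on a string is an integral over $\xi\in\R/\mathbb Z$ of packets of radius $\eta$ and size $\Lambda$. It is \emph{slow} if they have centres $Z(t,\xi)$ and speed $\Lambda$. It is \emph{fast} if they have centres $Z(t,\xi+\nu t)$ and speed $\nu^2$.

We write $\approx$ for equality up to a function of time which, together with its derivatives, is bounded by $\epsilon\eta\nu^C$. A \emph{remainder of order $n$} on a string is a sum of boundedly many terms of the following types, where $\partial^\alpha$ is a spatial derivative:
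\begin{enumerate}
\item[(i)] $\epsilon\nu^{-1}\partial^\alpha(\text{slow layer})$ or $\epsilon J^{-1}\partial^\alpha(\text{fast layer})$, with $|\alpha|\le n$.
\item[(ii)] $\sum_{j=1}^J\partial^\alpha(f_j-\tilde f_j)$ with $|\alpha|\le1$ and $\int f_j\approx\int\tilde f_j$. Here $f_j$ and $\tilde f_j$ are packets of size $\Lambda\epsilon J^{-1}\nu^{-|\alpha|}$ and speed $\nu^2$, with centres $z_j,\tilde z_j$ and radii $r,\eta$ respectively.
\end{enumerate}
\end{definition}

\begin{proof}[Proof of Proposition \ref{trains}]
In Steps 1--3 we consider a single string.

\emph{Step 1: the source of one pair.} Let $S_j=D_tq_j+\nabla^\perp\Delta^{-1}q_j\cdot\nabla q_j$. Where $\zeta=1$, equations \eqref{steady} and \eqref{ode} show that self-advection cancels the terms due to the translation $VT$ and to the rotation of $O$. What remains is
\begin{equation}\label{source}
S_j=\frac{d(Vr)}{dt}[\Omega]+Vr\frac{d(r\hat\kappa)}{dt}[\partial_\kappa\Omega]
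+\Div\Big(\big(v(x,t)-v(z_j,t)-\tfrac{\dot r}r(x-z_j)\big)q_j\Big).
\end{equation}
Since $\int\Omega(0,x)\,dx=0$, we can write $\Omega=\Div\Omega_0(x)+\kappa\,\Omega_1(\kappa,x)$ with smooth profiles supported in $B_1$. Hence
\[
[\Omega]=r\Div(O[\Omega_0])+r\hat\kappa[\Omega_1].
\]
On functions of $(t,\xi_j)$ we have $d/dt=\partial_t+\nu\partial_\xi$. So each of the quantities
\[
Vr^2,\qquad Vr\dot r,\qquad r\frac{d(Vr)}{dt},\qquad Vr\frac{d(r\hat\kappa)}{dt}-\frac\epsilon{\gamma J}\vartheta\cT\partial_\xi\kappa
\]
equals $\epsilon(J\nu)^{-1}$ times a slow function evaluated at $(t,\xi_j)$. It follows that
\[
q_j=f^0_j+\Div f^1_j,\qquad S_j=g^0_j+\Div g^1_j,
\]
with packets of centre $z_j$, radius $r$ and speed $\nu^2$. The size of $g_j^0$ is $\Lambda\epsilon/J$, and that of the other three is $\Lambda\epsilon/(J\nu)$.

To compute their integrals, we replace the argument $r\hat\kappa$ of the profiles by $0$, and $v(x,t)-v(z_j,t)$ by $(x-z_j)\cdot\nabla\tilde v(\tilde z_j,t)$. This gives slow functions $p_1,\dots,p_4$, independent of $j$, such that at $(t,\xi_j)$
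\begin{equation}\label{masses}
\int f_j^0\approx\frac{\epsilon p_1}{J\nu},\quad\int f_j^1\approx\frac{\epsilon p_2}{J\nu},\quad\int g_j^1\approx\frac{\epsilon p_3}{J\nu},\quad
\int g_j^0\approx\frac\epsilon J\Big(\zeta\vartheta\cT\partial_\xi\kappa+\frac{p_4}\nu\Big).
\end{equation}

Where $\zeta\neq1$, put $\bar q=Vr[\Omega]$. Then $S_j$ is $\zeta$ times the source of $\bar q$, plus $\dot\zeta\bar q+(\zeta^2-\zeta)\Div(\bar q\,\nabla^\perp\Delta^{-1}\bar q)$. The extra terms come from packets of size $\Lambda\nu^2r\le\epsilon\eta$, since $r\le\epsilon^2$ there. We absorb them in $g_j^0$ and $g_j^1$. The conclusions above then hold at all times.

\emph{Step 2: summation along the string.} Let $\mathsf s(t,\xi)=\frac12-\{J(\xi-\nu t)\}$, where $\{\cdot\}$ is the fractional part. Then $\partial_\xi\mathsf s=\sum_j\delta_{\xi_j}-J$ and $\partial_t\mathsf s=-\nu\partial_\xi\mathsf s$. For a slow function $p(t,\xi)$, define
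\begin{gather*}
\langle p\rangle=\int p\,\varphi_\eta(x-Z)\,d\xi,\qquad
\langle p\rangle_\sharp=\int\mathsf s\,p\,\varphi_\eta(x-Z)\,d\xi,\\
\langle p\rangle_J=\frac1J\sum_jp(t,\xi_j)\varphi_\eta(x-\tilde z_j).
\end{gather*}
The first is a slow layer. The second is a fast layer, as one sees by substituting $\xi+\nu t$ for $\xi$. Integration by parts gives
\begin{equation}\label{riemann}
\langle p\rangle_J-\langle p\rangle=J^{-1}\big(\Div\langle p\,\partial_\xi Z\rangle_\sharp-\langle\partial_\xi p\rangle_\sharp\big).
\end{equation}
By \eqref{masses}, up to terms of type (ii) we have
\[
\sum_jq_j=\frac\epsilon\nu\big(\langle p_1\rangle_J+\Div\langle p_2\rangle_J\big),\qquad
\sum_jS_j=\epsilon\langle\zeta\vartheta\cT\partial_\xi\kappa\rangle_J+\frac\epsilon\nu\big(\langle p_4\rangle_J+\Div\langle p_3\rangle_J\big).
\]

Applying \eqref{riemann} to $p_3$ would produce a term of order $2$ in the source. We remove it with the corrector
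\[
q_c=\frac\epsilon{J\nu}\Div\langle Lp_3/V\rangle_\sharp .
\]
Indeed,
\[
\tilde D_t\varphi_\eta(x-Z)=\big(\tilde v(x,t)-\tilde v(Z,t)\big)\cdot\nabla\varphi_\eta(x-Z)+(V/L-\nu)\,\partial_\xi\varphi_\eta(x-Z),
\]
and the first term on the right is a packet of size $\Lambda$. Integrating by parts in $\xi$, we find
\[
\tilde D_t\langle Lp_3/V\rangle_\sharp=-J\big(\langle p_3\rangle_J-\langle p_3\rangle\big)+\text{a fast layer}.
\]
We also have $\tilde D_t\Div f=\Div(\tilde D_tf-f\cdot\nabla\tilde v)$. Using \eqref{riemann} for the other terms, we conclude that
\begin{equation}\label{F}
F_\Gamma=\sum_jS_j+\tilde D_tq_c-\epsilon\zeta\vartheta\cT(\kappa'ds_\Gamma)*\varphi_\eta
\end{equation}
is a remainder of order $1$. Likewise $q_\Gamma=q_c+\sum_jq_j$ is a remainder of order $2$.

\emph{Step 3: estimates for remainders.} Let $F$ be a remainder of order $n\in\{1,2\}$. Let $\cP$ be an operator of order $-1-n$ of the kind considered in Lemma \ref{potential}, and let $\psi$ be a fixed test function. We claim that, with respect to $(\ell_*,A_*)$,
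\begin{equation}\label{claim}
|\cP F|_k\le C\epsilon\lambda^{-1}A_*^2,\qquad\|\psi*F\|_{C^{k+2}}\le C\epsilon\lambda^{-3}.
\end{equation}

For terms of type (i), the operator $\cP\partial^\alpha$ has order at most $-1$, and
\[
\int(\eta+|x-Z|)^{-1-a-b}\,d\xi\le\Lambda d_\Gamma^{-a-b}.
\]
Lemma \ref{potential} and \eqref{convert} bound their contribution by $\Lambda\epsilon(\nu^{-1}+\nu^{2k}J^{-1})\le\epsilon\lambda^{-3}$.

For terms of type (ii), consider first an index with $\rho_j>J^{-2}$. On the supports of $f_j$ and $\tilde f_j$, the kernel of $\cP\partial^\alpha$ has derivatives bounded by $J^C$. We pass to the rescaled variable of each packet, freeze the kernel at $\tilde z_j$, and use $\int f_j\approx\int\tilde f_j$. This bounds the term and its derivatives by $\epsilon\eta J^C$, which is negligible even after summation over $j$.

By \eqref{one}, at most one index has $\rho_j\le J^{-2}$. For this index $\nu\rho_j\le1$ and $\eta+|x-\tilde z_j|\geq\rho_j/2$. Lemma \ref{potential} therefore gives
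\[
|\nabla^a\partial_t^b\cP\partial^\alpha(f_j-\tilde f_j)|\le\frac{\Lambda\epsilon}{J\nu\rho_j}\,\nu^{2b}\rho_j^{-a-b}.
\]
Here $A_*^2\geq\theta/\rho_j\geq\nu^4$, so the first part of \eqref{claim} follows from \eqref{convert}. The second part follows from the same estimates for layers and from the freezing argument, which now applies to every $j$ because the kernel is smooth.

\emph{Step 4: the velocity and the stress.} From now on $q$, $q_c$ and $F$ denote the sums of $q_\Gamma$, $q_c$ and $F_\Gamma$ over all strings. Let $G$ be supported in $B_1$, smooth away from $0$, and equal to $\frac1{2\pi}\log|x|$ on $B_{1/2}$, with $\int G=0$. Then $\Delta G=\delta_0-\psi_0$, where $\psi_0$ is smooth and vanishes on $B_{1/2}$. Put
\[
w_j=\nabla^\perp G*q_j,\qquad w_c=\nabla^\perp G*q_c .
\]
Except for the centres $z_j$, all the data depend only on mollified quantities, so their derivatives of higher order cost powers of $\eta^{-C}$. Equation \eqref{ode} controls $m+1$ derivatives of $z_j$. Thus $f_j^0$ and $f_j^1$ are packets of size $\eta^{-C}r_j^2$ and speed $\eta^{-C}$, with $m+1$ time derivatives and as many spatial derivatives as needed. Lemma \ref{potential} gives the first bound in \eqref{wbound}. The second follows from the definition of $q_c$.

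We have $w_j=\nabla^\perp\Delta^{-1}q_j$ on the support of $q_j$, and $\cD(w_j\otimes w_j)=w_j\cdot\nabla(q_j-\psi_0*q_j)$. Also $\zeta\vartheta R=R$. Hence \eqref{stringid} and \eqref{F} give
\begin{equation}\label{total}
\curl\cN_v(w)+\cD R-\cD\Big(w\otimes w-\sum_jw_j\otimes w_j\Big)=\cD(\zeta\vartheta R_1)+E_1+E_0,
\end{equation}
where
\[
E_1=F+w\cdot\nabla\curl v,\qquad
E_0=(v-\tilde v)\cdot\nabla q_c-D_t(\psi_0*q)-\sum_jw_j\cdot\nabla(\psi_0*q_j).
\]
Each of the three terms of $E_0$ is $O(\epsilon\lambda^{-2})$ in $C^{k+1}$. For the first we use $\|v-\tilde v\|_{C^{m-1}}\le C\eta^m$, and for the second we use \eqref{claim}. The third is $O(\eta^{-C}\epsilon^2)$, since $\psi_0*q_j$ vanishes where $\rho_j<1/4$.

With $K$, $\psi_1$ and $\mathcal R$ from Lemma \ref{inverse}, we define
\[
R_2=\zeta\vartheta R_1+K*E_1+\mathcal R(E_0+\psi_1*E_1).
\]
By \eqref{total}, the argument of $\mathcal R$ equals $\partial_t\Delta(G*q)$ plus $\cD$ of a compactly supported stress. Since $\int G=0$, it is orthogonal to $1,x_1,x_2,|x|^2$. So $R_2$ is well defined and \eqref{localid} holds.

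The operators $F\mapsto K*F$ and $q\mapsto K*(\nabla\curl v\cdot\nabla^\perp G*q)$ have orders $-2$ and $-3$, after cutting off $\nabla\curl v$ outside $B_{10}$. Summing \eqref{claim} over at most $\lambda$ strings, we get $|K*E_1|_k\le C\epsilon A_*^2$. With $\psi_1$ in place of $K$, both operators have smooth kernels, and the proof of \eqref{claim} gives $\|\psi_1*E_1\|_{C^{k+1}}\le C\epsilon\lambda^{-2}$. Together with Proposition \ref{strings} and Lemma \ref{inverse}, this proves the bound on $R_2$. Derivatives of $\vartheta$ are harmless, as they cost only $\log(1/\epsilon)$.
\end{proof}

\section{On the convergence of the iteration}\label{sec5}

We now fix $\beta_0\in(\frac12,\frac23)$ so close to $\frac12$ that $\epsilon^{-3(2\beta_0-1)}\le\lambda^{1/4}$. This choice depends only on $n_1,\dots,n_4$.

\begin{proposition}\label{step}
Suppose that $v\in L^\infty(\R;L^2(\cU))$ and that $(v,R)$ has a gauge of finite cost $\mathcal C$. Then there are a divergence-free field $w\in\mathcal X$ and a stress $R'$, both smooth in $\cU\times\R$ and zero outside it, such that $\cN_v(w)+\Div(R-R')$ is a gradient on $\T^2$. Moreover, $(v+w,R')$ has a gauge of cost at most $\mathcal C/2$, and $\sup_t\|w(t)\|^2_{H^{\beta_0}}\le C\mathcal C$.
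\end{proposition}

\begin{proof}
\emph{Step 1: localisation.} For $P=(x_0,t_0)$, let $X_P$ be the trajectory of $v$ through $P$, and define the box
\[
Q_P(s)=\{(x,t):|t-t_0|<sc\,\tau(P),\ |x-X_P(t)|<sc\,\ell(P)\}.
\]
If $sc$ is small, then by \eqref{G1} the box lies in $\cU\times\R$, and on it $\ell$ and $A$ are within a factor $2$ of their values at $P$. By \eqref{G2} and Gr\"onwall's inequality, if $Q_P(s)$ meets $Q_{P'}(s)$ then $Q_{P'}(s)\subset Q_P(100s)$.

Choose a maximal disjoint family of boxes $Q_{P_i}(1/100)$, and write $Q_i=Q_{P_i}$. The boxes $Q_i(1)$ cover $\cU\times\R$. By comparing volumes, each $Q_i(30)$ meets boundedly many others, which we call its neighbours. Normalising bump functions on these boxes gives a smooth partition of unity $\chi_i$, supported in $Q_i(2)$, with $|\chi_i|_k\le C$.

In the $i$th box we use the frame that follows $X_{P_i}$, with units $c\ell(P_i)$ of length, $c\tau(P_i)$ of time and $A(P_i)$ of velocity. This change of variables preserves the form of $D_t$ and $\cN_v$. Neighbours have comparable units. Writing $\partial_t=D_t-v\cdot\nabla$ and using \eqref{G2}, we see by induction on the number of time derivatives that $(v,\chi_iR)$ satisfies \eqref{local}. We apply Propositions \ref{strings} and \ref{trains} in every box.

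We choose the initial values in \eqref{ode} one pair at a time. Each new centre is to stay at distance at least $\eta^3$, in its own units, from all earlier centres whenever both pairs are active. At most $C\lambda J$ earlier pairs matter, and their speeds are at most $C\nu$. The flow of \eqref{ode} is uniformly bi-Lipschitz. During a time interval of length $\eta^3/\nu$, an earlier pair therefore excludes a set of initial values of diameter at most $C\eta^3$. The total excluded area is at most $C\lambda J\nu\eta^3\ll\eta^2$, so a choice is possible.

Let $w$ be the sum of the fields from all the boxes, and let
\[
R'=\sum_iR_{2,i}+w\otimes w-\sum_jw_j\otimes w_j ,
\]
where $j$ now runs over all pairs. These sums are locally finite in $\cU\times\R$.

\emph{Step 2: the new gauge.} In each box we add $\lambda^{-3/4}(|t|-5)_+$ to the functions $d_\Gamma$ and $\rho_j$, without changing notation. This does not alter them where the perturbation of that box is supported. Define
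\[
\ell'=\min\Big\{\frac\ell\lambda,\ \frac{d_\Gamma}4,\ \rho_j\Big\},\qquad
\tilde\rho_j=\rho_j+J^2\ell'^2,\qquad
A'^2=\max\Big\{\lambda^{-3/2}A^2,\ \frac\theta{\tilde\rho_j}\Big\}.
\]
Here $\Gamma$ and $j$ range over the strings and pairs of all boxes with $(x,t)\in Q_i(20)$. Each entry is computed in the units of its box and then converted back. Near $\partial Q_i(20)$ the entries of the $i$th box are not extremal, so $\ell'$ and $A'$ are locally Lipschitz. Put $\tau'=\ell'/A'\le\tau$.

We check \eqref{G1} up to a constant, at first for the old derivative $D_t$. The spatial bounds follow from $|\nabla\ell'|\le1$ and $\ell'\le\rho_j$. Next, $|D_t\ell'|\le CA'$, as there are three cases.
\begin{itemize}
\item If $\ell'=\ell/\lambda$, then $|D_t\ell'|\le A/\lambda$.
\item If $\ell'=d_\Gamma/4$, then $d_\Gamma\le C/\lambda$. Since $\Gamma$ moves with $\tilde v$, we have $|D_td_\Gamma|\le Cd_\Gamma+\lambda^{-3/4}\le CA'$.
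\item If $\ell'=\rho_j$, then $4\rho_j\le d_\Gamma\le2\eta+\rho_j$ for the string of this pair. Hence $\rho_j\le\eta$ and $A'\geq\nu$, while $|D_t\rho_j|\le C\nu$.
\end{itemize}
Where $A'=\lambda^{-3/4}A$, the bound for $D_t\log A'$ is inherited from $A$. Where $A'^2=\theta/\tilde\rho_j$, we use $J\ell'\le\tilde\rho_j^{1/2}$ to get
\[
\tau'|D_t\log A'|\le C+\frac{C\nu\ell'}{(\theta\tilde\rho_j)^{1/2}}\le C+\frac{C\nu}{J\theta^{1/2}}\le C .
\]

We turn to \eqref{G2}. All seminorms now refer to $(\ell',A')$. In the units of a box, $\ell'\le C\ell_*$ and $A'\geq A_*/C$ for $|t|\le5$. Hence $|R_{2,i}|_k\le C\epsilon A'^2$. By \eqref{wbound} and \eqref{convert},
\[
|w_j|_{m+1}\le\eta^{-C}(r_j/\rho_j)^2,\qquad|w_c|_{m+1}\le\eta^{-C}\epsilon .
\]
Let $\mathcal S$ be the sum of these seminorms over all fields present at a given point. If $\rho_j\geq\epsilon^{1/4}$ for all the pairs involved, then $\mathcal S\le\eta^{-C}\epsilon^{1/2}$. Otherwise $\mathcal S\le\eta^{-C}$ and $A'^2\geq\theta\epsilon^{-1/4}/C$. In both cases
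\begin{equation}\label{small}
|w|_{m+1}\le\mathcal S\le\epsilon^{1/10}A'.
\end{equation}

The stress $w\otimes w-\sum w_j\otimes w_j$ is a sum of products. Because the centres are separated, each product has a factor whose seminorm is at most $\eta^{-C}\epsilon$. The seminorm of this stress is therefore at most $\eta^{-C}\epsilon\mathcal S\le\epsilon A'^2$. We conclude that $|R'|_k\le C\epsilon A'^2$ and $|\nabla(v+w)|_m\le C/\tau'$.

By \eqref{small} and Remark \ref{rem}(c), all these bounds persist for $D_t+w\cdot\nabla$. By Remark \ref{rem}(b), $(\ell'/C,CA')$ is a gauge for $(v+w,R')$, with $C$ independent of $\lambda$.

\emph{Step 3: the cost.} Consider a time slice of $Q_i(1)$, in the units of this box. At most $C\lambda$ strings and $C\lambda J$ pairs contribute, and
\[
\frac{A'^2}{\ell'}\le C\Big(\lambda^{-3/2}+\sum_j\frac\theta{\rho_j}\Big)\Big(\lambda+\sum_\Gamma\frac1{d_\Gamma}+\sum_{j'}\frac{\mathbf 1_{\rho_{j'}\le\eta}}{\rho_{j'}}\Big).
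\]
Up to scaling, the strings are uniformly bi-Lipschitz images of circles. So the part of a disc of radius $s$ within distance $d$ of a string has area at most $Csd$. With $\mathcal L=\log(1/\epsilon)$, dyadic decomposition gives
\begin{gather*}
\int\frac{dx}{d_\Gamma}\le C\mathcal L,\qquad\int\frac{dx}{\rho_j}\le C,\qquad\int\frac{dx}{\rho_jd_\Gamma}\le C\mathcal L^2,\qquad\int_{\rho_{j'}\le\eta}\frac{dx}{\rho_{j'}}\le C\eta,\\
\sum_{j'}\int_{\rho_{j'}\le\eta}\frac{dx}{\rho_j\rho_{j'}}\le C\lambda\mathcal L .
\end{gather*}
In the last sum, at most one centre per string is within $J^{-2}$ of $z_j$. It contributes at most $C\mathcal L$, and each other term is at most $C\eta J^2$. Altogether,
\[
\int\frac{A'^2}{\ell'}\,dx\le C\big(\lambda^{-1/2}+\theta J\lambda^2\big)\mathcal L^2\le C\lambda^{-1/2}\mathcal L^2 .
\]
Since $\ell'\geq\epsilon^3/C$, we have $\ell'^{\,1-2\beta_0}\le C\lambda^{1/4}$. The integral of $A^2\ell^{-2\beta_0}$ over the same slice is at least $1/C$. Summing over the boxes and using their bounded overlap, we find that the new cost is at most $C\lambda^{-1/4}\mathcal L^2\,\mathcal C$. This is at most $\mathcal C/2$ for large $\lambda$.

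\emph{Step 4: the Sobolev norm and the equation.} Extend $w$, $R'$ and $\ell'$ by zero. By \eqref{small}, $|w|\le A'$ and $|\nabla w|\le CA'/\ell'$. In the Gagliardo seminorm we use the gradient bound when $|x-y|\le C^{-1}\max\{\ell'(x),\ell'(y)\}$, and the bound on $|w|$ otherwise. This gives
\[
\|w(t)\|^2_{H^{\beta_0}}\le C\int_{\cU}A'^2\ell'^{\,-2\beta_0}\,dx\le C\mathcal C .
\]
As $w$ is continuous in time at every point, compactness of the Sobolev embedding gives $w\in\mathcal X$.

By \eqref{localid}, the local equation of each box holds up to a compactly supported curl-free field in the plane. Such a field is the gradient of a compactly supported function, so it vanishes against divergence-free test fields on $\T^2$. The local equations may be summed, because their terms are absolutely dominated by $C(A'+|v|A'+A'^2+A^2)\in L^\infty_tL^1_x$. The same domination shows that $\Div w=0$ on $\T^2$.
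\end{proof}

\begin{proof}[Proof of Theorem \ref{planar}]
We iterate Proposition \ref{step}. The $n$th perturbation has squared $H^{\beta_0}$ norm at most $C2^{-n}\mathcal C$, and the $n$th stress has $L^1$ norm at most $2^{-n}\mathcal C$, uniformly in time. So the sum $W$ of the perturbations belongs to $\mathcal X$ and obeys the stated bound. Since $\cN_v(w+w')=\cN_v(w)+\cN_{v+w}(w')$, the equations telescope, and we can pass to the limit.
\end{proof}

\section{Conclusion}\label{sec6}

We have shown that the helicity and the energy can be prescribed independently for weak solutions in $C_tH^\beta$, for some $\beta>1/2$. A criterion for helicity conservation must therefore assume more than the regularity that defines the helicity, even for solutions of constant energy. Corollary \ref{compact} also shows that weak solutions of this regularity are not unique, in two or in three dimensions.

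The sharp threshold remains open. We have not optimised $\beta$, and we do not show that our solutions lie in the class $L^3_tW^{1/2+,3}$ in which the local balance of \cite{BT} is derived. One would like to have examples in $L^3_tB^s_{3,\infty}$ for every $s<2/3$. For $s>1/3$ such solutions conserve energy, whereas our iteration creates and removes vortex pairs freely. A further idea seems to be needed for that range.

\appendix
\section{Vortex pairs and potential estimates}\label{app}

Travelling and rotating vortex pairs have been constructed by many authors, see \cite{SVS,HH,DDMP}. We need a smooth family that passes through zero curvature, so we include a proof along the usual lines.

\begin{lemma}\label{pairs}
There is a smooth function $\Omega(\kappa,x)$, defined for small $|\kappa|$ and supported in $|x|\le1/2$, such that
\begin{equation}\label{steady}
(\nabla^\perp\Delta^{-1}\Omega-e_1-\kappa x^\perp)\cdot\nabla\Omega=0,
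\end{equation}
and $\int\Omega\,dx=\gamma\kappa+O(\kappa^2)$ with $\gamma>0$.
\end{lemma}

\begin{proof}
Let $F\in C^\infty(\R)$ be positive on $(-\infty,1)$ and zero elsewhere. Let $\bar\psi(s)$, $s=|x|$, be the radial solution of $\Delta\bar\psi=F(\bar\psi)$ with $\bar\psi(0)=0$. Then $\bar\psi'>0$ for $s>0$, and $\bar\psi\to\infty$. Fix a closed disc $B$ centred at $0$ with $\bar\psi>2$ on $\partial B$.

Take $\psi_\pm\in C(B)$ even in $x_1$ and close to $\bar\psi$, and extend $F(\psi_\pm)$ by zero. For $L$ large and $\alpha$ small, put $a_\pm=\alpha\pm1$ and
\[
\omega=\sum_\pm a_\pm F(\psi_\pm)(x\mp Le_2),\qquad\Psi=\Delta^{-1}\omega+c_1x_2-\tfrac12c_2|x|^2 .
\]
The constants $c_1,c_2$ are determined by requiring $\nabla\Psi(\pm Le_2)=0$. We shall solve
\[
a_\pm\psi_\pm=\Psi(\cdot\pm Le_2)-\Psi(\pm Le_2)\quad\text{on }B,
\]
which implies $\nabla^\perp\Psi\cdot\nabla\omega=0$. Write $\Pi f=f-f(0)-x\cdot\nabla f(0)$. The system reads $\psi_\pm=\Pi\Delta^{-1}F(\psi_\pm)+H_\pm$, where $H_\pm$ is smooth in $(\psi_+,\psi_-,\alpha,1/L)$ and vanishes at $1/L=0$.

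There the linearisation is $I-\Pi\Delta^{-1}F'(\bar\psi)$, a compact perturbation of the identity. Let $\phi$ lie in its kernel. It extends to a solution of $\Delta\phi=F'(\bar\psi)\phi$ in the plane, with $\phi(0)=0$ and $\nabla\phi(0)=0$. Its angular modes $0$ and $1$ vanish, by uniqueness for the radial equations. A mode $\phi_n$ with $n\geq2$ decays like $s^{-n}$. The function $g=\bar\psi'$ solves the equation for the mode $1$, so $f=\phi_n/g$ satisfies
\[
(sg^2f')'=(n^2-1)s^{-1}g^2f .
\]
Multiplying by $f$ and integrating gives $f=0$. The implicit function theorem now yields solutions that depend smoothly on $(\alpha,1/L)$. They are smooth in $x$ by elliptic regularity.

The integral of $\omega\nabla^\perp\Psi$ over each vortex is zero, and the self-induced velocity does not contribute to it. With $M=\int F(\bar\psi)\,dx$, these two identities give
\[
Lc_1\to\frac M{4\pi},\qquad L^2c_2\to\frac{\alpha M}{4\pi},\qquad\text{while}\qquad\int\omega\,dx\to2\alpha M,
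\]
as $L\to\infty$, in $C^1$ with respect to $\alpha$. For $\alpha=0$, uniqueness shows that $\omega$ is odd in $x_2$, so $c_2=\int\omega=0$. We fix a large $L$, divide $\omega$ by $c_1$, and use $\kappa=c_2/c_1$ as the parameter. A dilation then gives the required support.
\end{proof}

\begin{lemma}\label{potential}
Let $n\geq0$ be an integer. Let $\cP(t)$ be pseudodifferential operators of order $n-2$ on $\R^2$, whose symbols and their time derivatives are bounded in $S^{n-2}_{1,0}$. Let $f$ be a packet as in Definition \ref{packet}, and put $\rho=\varrho+|x-z|$. Then, on bounded sets,
\[
|\nabla^a\partial_t^b\cP f|\le CM\mu^b\rho^{-n-a-b}\log(2/\varrho).
\]
The estimate holds at each fixed time. It uses $b$ time derivatives, and a number of other derivatives of the symbol and of the profile that depends only on $n+a+b$.
\end{lemma}

\begin{proof}
We have $\partial_tf=\mu(f_0+\Div f_1)$, where $f_0,f_1$ are packets of size $CM$. Absorbing spatial derivatives into $\cP$, we may assume that $a=b=0$. The piece of $\cP$ at frequency $2^i$ has a kernel bounded by $C2^{in}(1+2^i|x-y|)^{-n-1}$. If $2^i\varrho\le1$, it contributes at most $CM2^{in}(1+2^i\rho)^{-n-1}$. If $2^i\varrho>1$, the same bound follows by integrating by parts against the smooth profile. Summing over $i\geq0$ gives the result.
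\end{proof}

\begin{lemma}\label{inverse}
There are a stress $K$ and a smooth function $\psi_1$, both supported in $B_1$, such that convolution with $K$ has order $-2$ and $S=\cD(K*S)+\psi_1*S$ for all $S$.

Moreover, let $S\in C_c^\infty((-10,10)^2)$ be orthogonal to $1,x_1,x_2,|x|^2$. Then $S=\cD(\mathcal RS)$ for a smooth stress $\mathcal RS$ supported in the same square. The operator $\mathcal R$ is linear, and $\|\mathcal RS\|_{C^k}\le C\|S\|_{C^{k+1}}$, also when $S$ depends on time.
\end{lemma}

\begin{proof}
We have $\cD R=(\partial_1^2-\partial_2^2)R_{12}+\partial_1\partial_2(R_{22}-R_{11})$. Let $E$ be a smooth truncation of $|x|^2\log|x|/(8\pi)$, the fundamental solution of $\Delta^2$. Put $K_{12}=(\partial_1^2-\partial_2^2)E$ and $K_{22}=-K_{11}=2\partial_1\partial_2E$. Then $\cD K=\Delta^2E=\delta_0-\psi_1$.

A compactly supported function of mean zero in a square is the divergence of a compactly supported field. One obtains the field by integrating in one variable at a time, with no loss of derivatives. Doing this twice gives $S=\sum\partial_i\partial_jS_{ij}$. This has the form $\cD R+\Delta f$ with $f=(S_{11}+S_{22})/2$. Since $4\int f=\int|x|^2S=0$, we can write $f=\partial_1g_1+\partial_2g_2$. Finally,
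\[
\Delta\partial_1g_1=(\partial_1^2-\partial_2^2)\partial_1g_1+2\partial_1\partial_2(\partial_2g_1)
\]
lies in the range of $\cD$, and so does $\Delta\partial_2g_2$ by symmetry.
\end{proof}

\end{document}
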